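\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\{0,1\}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\nrm}[2]{\|#1\|_{#2}}
\newcommand{\pdt}{$\oplus$-DT}

\title{Nearly Optimal Parity Decision Trees for\\
Boolean Functions with Small Spectral Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:\B^n\to\B$ have spectral norm $\sum_\gamma|\hat f(\gamma)|\le A$, where $A\ge2$.
Shpilka, Tal and Volk showed that $f$ has a parity decision tree of size $2^{A^2}n^{2A}$,
and Sanders showed that $f$ is a signed sum of $\exp(A^{3+o(1)})$ indicators of subspaces.
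We improve both bounds.
\begin{enumerate}
\item $f$ has a parity decision tree of size $n^{O(A)}$.
\item This is optimal: for $A\ge 6$ and $n\ge A^5$, some such $f$ needs size $n^{\Omega(A)}$.
\item There is a parity decision tree of size $2^{O(A\log A)}$, independent of $n$, on each
leaf of which $f$ is a signed sum of $O(A)$ indicators of affine subspaces. Hence $f$ is a
signed sum of $2^{O(A\log A)}$ indicators of subspaces.
\item $O(A\log A)$ membership queries to affine subspaces suffice to evaluate $f$, and so do
$O(A\log A)$ randomized parity queries. Both bounds are optimal up to the logarithm.
\end{enumerate}
The first two results extend to $\Z_p^n$ for every fixed prime $p$.
\end{abstract}

\section{Introduction}

The spectral norm $\|\hat f\|_1=\sum_\gamma|\hat f(\gamma)|$ is a basic measure of the
complexity of a Boolean function. When it is small, $f$ can be learned from queries
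\cite{KM93}, and $f(x\oplus y)$ has a short randomized protocol \cite{Gro97}. There are two
standard ways to build functions of small norm. The indicator of an affine subspace has
norm $1$, so a signed sum of $L$ such indicators has norm at most $L$. Likewise, a parity
decision tree (\pdt) with $L$ leaves computes a function of norm at most $L$.

Both constructions have converses. Let $f:\Z_2^n\to\B$ satisfy $\|\hat f\|_1\le A$. Green and
Sanders \cite{GS08} proved that
\begin{equation}\label{eq:GS}
f=\sum_{i=1}^{L}\pm\ind{V_i}
\end{equation}
for some subspaces $V_i$, with $L\le 2^{2^{O(A^4)}}$. Sanders \cite{San19} reduced this to
$L\le\exp(A^{3+o(1)})$. Shpilka, Tal and Volk \cite{STV17} proved that $f$ has a \pdt{} of
size $2^{A^2}n^{2A}$. To our knowledge, the last two bounds are the best in the literature.

Shpilka, Tal and Volk suggested that the right bound on the size might be
$\mathrm{poly}(n,A)$. This is ruled out by the sink function of Chattopadhyay, Mande and
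Sherif \cite{CMS20}, which has $n=\Theta(A^2)$ variables and needs size $2^{\Omega(A)}$.
That example leaves room for a bound as small as $2^{O(A)}\mathrm{poly}(n)$. Thus neither
the factor $2^{A^2}$ nor the factor $n^{2A}$ was known to be necessary. We show that the
first can be removed and that the second cannot, up to the constant in its exponent.

\subsection{Our results}

Throughout, $A\ge2$ is a real number and logarithms are to base $2$ unless written $\ln$.
We begin with the upper bound.

\begin{theorem}\label{thm:upper}
Let $f:\Z_2^n\to\B$ satisfy $\|\hat f\|_1\le A$, and let $0<\epsilon\le1$. Then $f$ has a
\pdt{} of size at most
\[
A^{80A/\epsilon}\binom{n}{\le(1+\epsilon)A}.
\]
In particular, for $n\ge 2$ it has a \pdt{} of size $n^{O(A)}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For all $A\ge6$ and $n\ge A^4$ there is $f:\Z_2^n\to\B$ with $\|\hat f\|_1\le A$ such that
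every \pdt{} computing $f$ has size at least $(n/A^4)^{(A-2)/4}$.
\end{theorem}

So for $A\ge 6$ and $n\ge A^5$, the worst-case size is $n^{\Theta(A)}$. Truncating the tree
of Theorem~\ref{thm:upper} gives a shallow approximation.

\begin{theorem}\label{thm:approx}
Let $f:\Z_2^n\to\B$ satisfy $\|\hat f\|_1\le A$, and let $0<\delta<1$. There is a \pdt{} of
depth $O(A\log A+\log(1/\delta))$ and size $A^{O(A)}(\log(2/\delta))^{2A}$ that agrees with
$f$ on all but a $\delta$ fraction of the inputs.
\end{theorem}

The next theorem shows that the dependence on $n$ comes entirely from testing membership in
$O(A)$ affine subspaces.

\begin{theorem}\label{thm:structure}
Let $f:\Z_2^n\to\B$ satisfy $\|\hat f\|_1\le A$. There is a \pdt{} with $A^{O(A)}$ leaves such
that the restriction of $f$ to each leaf is a signed sum of at most $20A$ indicators of
affine subspaces.
\end{theorem}

\begin{corollary}\label{cor:main}
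Let $f:\Z_2^n\to\B$ satisfy $\|\hat f\|_1\le A$. Then:
\begin{enumerate}
\item $f$ has a representation \eqref{eq:GS} with $L\le2^{O(A\log A)}$.
\item $f$ has a decision tree of depth $O(A\log A)$ whose queries test membership in affine
subspaces.
\item $f$ has a randomized \pdt{} of depth $O(A\log A)$ that errs with probability at most
$1/3$ on every input.
\end{enumerate}
\end{corollary}

The sink function has norm at most $A$ and randomized \pdt{} depth $\Omega(A)$ \cite{CMS20}.
Hence item 3 is optimal up to the factor $\log A$. So is item 2, since we derive item 3 from
it with only a constant loss. The analogs of Theorems~\ref{thm:upper} and~\ref{thm:lower} over
$\Z_p^n$ are given in Theorem~\ref{thm:p}.

\subsection{Comparison with earlier work}

The bound $2^{A^2}n^{2A}$ of \cite{STV17} beats the trivial bound $2^n$ only for $A<\sqrt n$.
Theorem~\ref{thm:upper} does so for $A$ up to a constant multiple of $n/\log n$.
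Theorem~\ref{thm:approx} improves the depth $O(A^2+\log(1/\delta))$ of \cite{STV17}. Unlike
that paper, we make no claim about learning the tree. Tsang, Wong, Xie and Zhang
\cite{TWXZ13} showed that $f$ is constant on an affine subspace of co-dimension $O(A)$. This
gives one short path in a tree, whereas a size bound must control every path. Strong bounds on
the depth are known for functions of small $\Z_2$-degree \cite{TWXZ13,Zha26}; we make no
assumption on the degree.

Item 1 of Corollary~\ref{cor:main} lowers the exponent in Sanders's bound from $A^{3+o(1)}$
to $O(A\log A)$. His theorem holds for all integer-valued functions, while our proof uses
that $f$ is Boolean. We use the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners
and Tao \cite{GGMT25}, which Ohrysko, Sanders and Wojciechowski \cite{OSW26} have also applied
to almost integer-valued functions of small norm. That theorem alone does not account for the
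gain: as Sanders explains in \cite{San19}, the exponent $3$ also arises in a second part of
his argument. For item 2, the bound that follows from \cite{San19} is $\exp(A^{3+o(1)})$. For
item 3, the best bound we know of is $O(A^2)$, obtained by sampling Fourier coefficients as in
\cite{Gro97}.

\subsection{Proof idea}

The tree of \cite{STV17} folds the two largest Fourier coefficients onto each other. When $f$
is biased, this saves a constant in the norm on one of the two branches, and we use the same
step. When $f$ is balanced, it may save only about $1/A$, which is the source of the factor
$2^{A^2}$. In that case we find a subspace of some dimension $k$ that carries spectral mass
$\Omega(k/\log A)$, and query a basis for it. This saves $\Omega(1/\log A)$ per query on
\emph{every} branch. The subspace comes from a Riesz product estimate, which is a dual form of
an argument of M\'ela \cite{Mel82}.

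The function in Theorem~\ref{thm:lower} is a variant of the sink function of \cite{CMS20}.
Each vertex of a complete graph is given a difference of two linear subspaces in place of a
subcube. An adversary can then choose, about $A/4$ times, the moment at which to reveal a
nonzero entry.

For Theorem~\ref{thm:structure} we follow the plan of \cite{GS08,San19}: find a subspace by a
Freiman-type theorem, remove the corresponding part of the spectrum, and repeat. In those
papers the remainder is only close to integer-valued, and the error may double in each round,
so exponentially good precision is needed. We make parity queries before subtracting
anything, which keeps the remainder exactly integer-valued. The remainder need not be
Boolean, but an application of the isolation argument of Mulmuley, Vazirani and Vazirani
\cite{MVV87} concentrates it on a set where it differs from $f$ by a constant.

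\subsection{Organization}

Section~\ref{sec:prelim} sets up notation. Theorems~\ref{thm:upper}, \ref{thm:lower} and
\ref{thm:approx} are proved in Section~\ref{sec:trees}, and Theorem~\ref{thm:structure} and
Corollary~\ref{cor:main} in Section~\ref{sec:structure}. Section~\ref{sec:p} treats $\Z_p^n$,
and Section~\ref{sec:open} lists open problems.

\section{Notation and Basic Results}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $\binom n{\le k}=\sum_{0\le i\le k}\binom ni$.

\subsection{Flats and parity decision trees}

A \emph{flat} is a nonempty affine subspace $Z\subseteq\Z_2^n$. It is a coset of a linear
subspace, which we denote by $\vec Z$. If $H\subseteq Z$ are flats and $x\in Z\setminus H$,
then a uniformly random affine function $Z\to\Z_2$ vanishing on $H$ is zero at $x$ with
probability exactly $1/2$.

A \emph{\pdt{} on $Z$} is a binary tree in which each internal node queries an affine function
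of the input $x\in Z$ and branches on the answer. Its \emph{size} is its number of leaves. It
\emph{computes} $f$ if $f$ is constant on the set of inputs reaching each leaf. In the trees
we construct, a query whose answer is already determined is skipped. We can therefore identify
each node with the flat of inputs that reach it. A randomized \pdt{} is a distribution over
trees with labeled leaves.

\subsection{Fourier transform}

Choosing an origin identifies a flat $Z$ with $\vec Z$. A function $F:Z\to\R$ then has an
expansion $F=\sum_\gamma\hat F(\gamma)\chi_\gamma$. Here $\gamma$ ranges over the linear forms
on $\vec Z$, $\chi_\gamma=(-1)^{\gamma}$, and $\hat F(\gamma)=\E_Z[F\chi_\gamma]$, where $\E_Z$
is the average over $Z$. A change of origin affects only the signs of the coefficients. For a
flat $Y\subseteq Z$, we write $\nrm FY$ for the spectral norm of the restriction $F|_Y$. For
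a subspace $U\subseteq\vec Z$, we put $P_UF(x)=\E_{u\in U}F(x+u)$. Annihilators are denoted by
$\perp$.

\begin{lemma}\label{lem:facts}
Let $Y\subseteq Z$ be flats and let $F:Z\to\R$.
\begin{enumerate}
\item For every linear form $\xi$ on $\vec Y$,
\begin{equation}\label{eq:fibre}
|\widehat{F|_Y}(\xi)|
=\sum_{\gamma:\,\gamma|_{\vec Y}=\xi}|\widehat{F\ind Y}(\gamma)|
\le\sum_{\gamma:\,\gamma|_{\vec Y}=\xi}|\hat F(\gamma)|.
\end{equation}
Hence $\nrm FY=\nrm{F\ind Y}Z\le\nrm FZ$ and $\nrm{\ind Y}Z=1$.
\item $P_UF=\sum_{\gamma\in U^\perp}\hat F(\gamma)\chi_\gamma$. Hence
$\nrm FZ=\nrm{P_UF}Z+\nrm{F-P_UF}Z$.
\item $\max|F|\le\nrm FZ$. If $F$ is integer-valued, then
$\max|\hat F|\le\E_Z|F|\le\E_ZF^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place the origin in $Y$. There are $|Z|/|Y|$ forms $\gamma$ extending $\xi$. Their
coefficients $\hat F(\gamma)$ add up to $\widehat{F|_Y}(\xi)$, and each of them satisfies
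$\widehat{F\ind Y}(\gamma)=\frac{|Y|}{|Z|}\widehat{F|_Y}(\xi)$. This proves item 1. The other
items follow from the definitions.
\end{proof}

\subsection{Sets with many additive quadruples}

The following result is used only in Section~\ref{sec:structure}.

\begin{theorem}[\cite{TV06,GGMT25}]\label{thm:pfr}
There is an absolute constant $C_1\ge1$ with the following property. Let $K_0\ge2$, and let
$S\subseteq\Z_2^n$ be a nonempty set in which $x_1+x_2=x_3+x_4$ has at least $|S|^3/K_0$
solutions. Then some flat $V$ satisfies $|V|\le|S|$ and $|S\cap V|\ge K_0^{-C_1}|S|$.
\end{theorem}

Indeed, the Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV06} gives $S'\subseteq S$
with $|S'|\ge K_0^{-O(1)}|S|$ and $|S'+S'|\le K'|S'|$, where $K'=K_0^{O(1)}$. By
\cite{GGMT25}, $S'$ is covered by at most $2(K')^{12}$ cosets of a subspace of size at most
$|S'|$. Take for $V$ the coset that contains the most points of $S'$.

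\section{The size of parity decision trees}\label{sec:trees}

\subsection{Basic tools}

Our main tool says that a bounded function with substantial $L_2$ norm has a subspace of
frequencies whose spectral mass is nearly proportional to its dimension.

\begin{lemma}[Main Lemma]\label{lem:heavy}
Let $h:Z\to[-2,2]$ satisfy $\nrm hZ\le A$, and put $M=\max|\hat h|$. Let $a\ge0$ and
$\lambda>0$. If
\[
\E_Zh^2>aM+10\lambda\log A,
\]
then some subspace $\Lambda$ of linear forms satisfies
$\sum_{\gamma\in\Lambda}|\hat h(\gamma)|>a+\lambda\dim\Lambda$.
\end{lemma}

We first bound the mass on independent frequencies, by M\'ela's method \cite{Mel82}.

\begin{lemma}\label{lem:riesz}
Let $h:Z\to[-2,2]$ satisfy $\nrm hZ\le A$. If $\gamma_1,\dots,\gamma_k$ are linearly
independent, then $\sum_i|\hat h(\gamma_i)|\le10\log A$.
\end{lemma}

\begin{proof}
Let $\sigma_i=\pm1$ be the sign of $\hat h(\gamma_i)$, and consider the polynomial
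\[
p(\rho)=\E_Z\Big[h\prod_{i=1}^k(1+\rho\sigma_i\chi_{\gamma_i})\Big]=\sum_ja_j\rho^j.
\]
For $|\rho|\le1$ the product is nonnegative and has mean $1$, so $|p(\rho)|\le2$. The subset
sums of the $\gamma_i$ are distinct, so $\sum_j|a_j|\le A$. Moreover
$a_1=\sum_i|\hat h(\gamma_i)|$.

Let $d=\lceil\log A\rceil$ and $q(\rho)=\sum_{j\le d}a_j\rho^j$. For $|\rho|\le1/2$ we have
$|q(\rho)|\le2+A2^{-d-1}\le5/2$. Bernstein's inequality states that a polynomial of degree at
most $d$, bounded by $1$ on $[-1,1]$, has derivative at most $d$ in absolute value at $0$.
After rescaling, it gives $a_1=q'(0)\le5d\le10\log A$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
Suppose that there is no such subspace. List the linear forms in non-increasing order of
$|\hat h|$, and keep each form that is outside the span of its predecessors. This gives a
basis $\gamma_1,\gamma_2,\dots$. Every $\gamma$ with $|\hat h(\gamma)|>t$ lies in the span of
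those $\gamma_i$ with $|\hat h(\gamma_i)|>t$. By Parseval's identity,
\begin{align*}
\E_Zh^2=\int_0^M\sum_{\gamma:\,|\hat h(\gamma)|>t}|\hat h(\gamma)|\,dt
&\le\int_0^M\Big(a+\lambda\cdot\#\{i:|\hat h(\gamma_i)|>t\}\Big)\,dt\\
&=aM+\lambda\sum_i|\hat h(\gamma_i)|.
\end{align*}
By Lemma~\ref{lem:riesz}, this contradicts the hypothesis.
\end{proof}

The second tool is a version, for real-valued functions, of the folding argument of
\cite{STV17,TWXZ13}.

\begin{lemma}\label{lem:fold}
Let $g:Z\to\R$ satisfy $\max|\hat g|\le M$, and let $Y\subset Z$ have co-dimension $1$. Then
\[
\E_Zg^2-\E_Yg^2\le M\big(\nrm gZ-\nrm gY\big).
\]
\end{lemma}

\begin{proof}
Place the origin in $Y$. Restriction replaces pairs of coefficients $u,v$ by their sums
$u+v$. Each pair contributes $-2uv$ to the left side and $M(|u|+|v|-|u+v|)$ to the right
side. If $uv\ge0$, the first contribution is at most $0$ and the second is $0$. Otherwise the
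second equals $2M\min\{|u|,|v|\}\ge2|uv|$.
\end{proof}

\begin{corollary}\label{cor:fold}
Let $F:Z\to\Z$ be not identically zero, and let $Y\subseteq Z$ be a flat. Then
\[
\nrm FZ-\nrm FY\ge1-\E_YF^2/\E_ZF^2.
\]
\end{corollary}

\begin{proof}
Take flats $Z=Z_0\supset\dots\supset Z_k=Y$, each of co-dimension $1$ in the previous one. Put
$v_i=\E_{Z_i}F^2$ and $d_i=\nrm F{Z_{i-1}}-\nrm F{Z_i}\ge0$. By Lemma~\ref{lem:facts} we may
apply Lemma~\ref{lem:fold} on $Z_{i-1}$ with $M=v_{i-1}$, which gives $v_i\ge(1-d_i)v_{i-1}$.
If $\sum_i d_i\ge1$ there is nothing to prove. Otherwise
$v_k\ge v_0\prod_i(1-d_i)\ge v_0(1-\sum_id_i)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:upper}, \ref{thm:approx} and \ref{thm:lower}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For a flat $Z$, let
\[
N(Z)=\nrm{f-\E_Zf}Z=\min_{c\in\R}\nrm{f-c}Z.
\]
This quantity lies in $[0,A]$ and does not increase when we pass to a smaller flat. Put
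$\eta=\epsilon/4$ and $\lambda=\eta/(20\log A)$. We build the tree from the root. Suppose that
$f$ is not constant on the current flat $Z$, and put $\alpha=\E_Zf$ and $g=f|_Z-\alpha$. There
are two cases.

\begin{enumerate}
\item \emph{Biased case: $\min\{\alpha,1-\alpha\}\le\eta$.} By symmetry between $f$ and $1-f$,
assume that $\alpha\le\eta$. Query a form $\gamma$ that attains $\theta=\max|\hat g|>0$. On one
of the two children, say $Y$, the mean of $f$ is $\alpha-\theta$. Call the answer leading to
$Y$ \emph{good}. Since $g^2=(1-2\alpha)f+\alpha^2$, we have
$\E_Zg^2-\E_Yg^2=(1-2\alpha)\theta$. Lemma~\ref{lem:fold} gives
\[
N(Y)\le\nrm gY\le N(Z)-(1-2\alpha)\le N(Z)-(1-\epsilon/2).
\]

\item \emph{Balanced case: $\eta<\alpha<1-\eta$.} Now
$\E_Zg^2=\alpha(1-\alpha)>\eta/2=10\lambda\log A$. Lemma~\ref{lem:heavy} with $a=0$ gives a
subspace $\Lambda$ with $\sum_{\gamma\in\Lambda}|\hat g(\gamma)|>\lambda\dim\Lambda$. It is
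nonzero because $\hat g(0)=0$. Query a basis of $\Lambda$. On every resulting flat $Y$ the
characters in $\Lambda$ are constant, so \eqref{eq:fibre} gives
$N(Y)\le N(Z)-\lambda\dim\Lambda$.
\end{enumerate}

Every query lowers the dimension, so each path has length at most $n$. A path contains at most
$A/\lambda$ queries made in the balanced case. It contains at most
$A/(1-\epsilon/2)\le(1+\epsilon)A$ good answers.

Encode a leaf by two pieces of data. The first is the string of answers to its balanced-case
queries, padded with zeros to length $\lfloor A/\lambda\rfloor$. The second is the set of
$i\in[n]$ for which its $i$-th biased-case query received the good answer. Two distinct leaves
get different codes, as one sees at the node where their paths part. Since
$2^{A/\lambda}=A^{80A/\epsilon}$, the size bound follows.

For the last assertion take $\epsilon=1$. If $A\le n$, the size is at most
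$n^{80A}(n+1)^{2A}=n^{O(A)}$. If $A>n$, querying all the variables gives size $2^n\le n^A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Take the tree above with $\epsilon=1$, and let $T=\lceil8A+8\ln(1/\delta)\rceil$. Stop with an
arbitrary output whenever a path is about to make its $(T+1)$-st biased-case query. The depth
is at most $80A\log A+T$. The same encoding bounds the size by
$A^{80A}(T+1)^{2A}\le A^{O(A)}(\log(2/\delta))^{2A}$.

On a uniformly random input, each biased-case query gets the good answer with probability
$1/2$, conditioned on the past. A stopped path has at most $2A\le T/4$ good answers among $T$.
By Hoeffding's inequality this has probability at most $e^{-T/8}\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\lfloor A/2\rfloor\ge3$, $t_0=\lfloor n/m^3\rfloor$ and $b=t_0(m-1)$. The input is an
array $u$ with an entry $u_{ij}\in\Z_2^b$ for each ordered pair of distinct $i,j\in[m]$. This
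uses $m(m-1)b\le n$ bits. The function ignores the other bits, and we fix them to zero.

Let $H_i$ be the subspace of arrays in which column $i$ is zero and all entries of row $i$ are
equal. Let $H_i'\subset H_i$ be the subspace in which row $i$ is zero as well. For $i\ne j$,
we have $u_{ij}\ne0$ on $H_i\setminus H_i'$ and $u_{ij}=0$ on $H_j$. Hence the sets
$H_i\setminus H_i'$ are disjoint, and
\[
f=\sum_{i=1}^m\big(\ind{H_i}-\ind{H_i'}\big)
\]
is Boolean, with $\|\hat f\|_1\le2m\le A$.

For integers $t,k\ge0$, a \emph{$(t,k)$-flat} is a flat of the following form. There is a set
$I\subseteq[m]$ with $|I|\ge2k-1$, such that:
\begin{itemize}
\item for $i\in I$, the entries of row $i$ range independently over a subspace
$D_i\subseteq\Z_2^b$ of dimension at least $t(m-1)$;
\item for $i\notin I$, row $i$ is fixed, has at most one nonzero entry, and is zero in the
columns indexed by $I$.
\end{itemize}
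We claim that a tree computing $f$ on a $(t,k)$-flat $Y$ has at least $\binom t{\le k}$ leaves.
We use induction on the size of the tree. The claim is trivial if $t=0$ or $k=0$, so let
$t,k\ge1$.

First, $f$ is not constant on $Y$. If all rows in $I$ are zero, then no row consists only of
nonzero entries (here we use $m\ge3$), so $f=0$. If one row $i\in I$ is filled with a nonzero
vector of $D_i$ and the other rows in $I$ are zero, then $f=1$. Hence the root makes a query,
say $\sum_{i\ne j}\langle\beta_{ij},u_{ij}\rangle$. If this query is constant on $Y$, we apply
the induction hypothesis to the corresponding subtree.

Otherwise there are $i\in I$, $j\ne i$ and $d\in D_i$ with $\langle\beta_{ij},d\rangle\ne0$.
For $l\in I$, let $D_l'\subseteq D_l$ be the subspace annihilated by all the $\beta_{ll'}$,
$l'\ne l$. Its dimension is at least $(t-1)(m-1)$. Replacing each $D_l$ by $D_l'$ gives a
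$(t-1,k)$-flat $Y_0\subseteq Y$.

To define a second flat $Y_1\subseteq Y$, fix row $i$ to have $d$ in column $j$ and zeros
elsewhere. Fix row $j$ to zero if $j\in I$. Let the entries of each row
$l\in I\setminus\{i,j\}$ range over $D_l'$. Then $Y_1$ is a $(t-1,k-1)$-flat with index set
$I\setminus\{i,j\}$. The query is constant on each of $Y_0$ and $Y_1$, and its two values
differ by $\langle\beta_{ij},d\rangle$. So the two flats go to different subtrees, and the
number of leaves is at least
\[
\binom{t-1}{\le k}+\binom{t-1}{\le k-1}=\binom t{\le k}.
\]
This proves the claim.

The set of all arrays is a $(t_0,k_0)$-flat for $k_0=\lceil m/2\rceil$. We have
$(A-2)/4\le k_0\le A/2$ and $t_0\ge4n/A^3$, so $t_0/k_0\ge n/A^4\ge1$. The size is therefore at
least $\binom{t_0}{k_0}\ge(t_0/k_0)^{k_0}\ge(n/A^4)^{(A-2)/4}$.
\end{proof}

\section{A structure theorem independent of the dimension}\label{sec:structure}

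Fix $f:\Z_2^n\to\B$ with $\|\hat f\|_1\le A$. A \emph{decomposition} on a flat $Z$ is an
identity
\[
f|_Z=F+\sum_{t=1}^L\pm\ind{H_t},
\]
where $H_1,\dots,H_L\subseteq Z$ are flats, not necessarily distinct. The remainder $F$ is
integer-valued. The \emph{potential} of the decomposition is
\[
\Phi=20\nrm FZ+L.
\]
A decomposition restricts to any smaller flat, where we drop the terms that vanish, and the
potential does not increase. We start from $F=f$ and $L=0$, and all our decompositions will
have $\Phi\le20A$. In particular $\nrm FZ\le A$ and $L\le20A$. For $X\subseteq Z$ we write
\[
\mu(X)=\sum_{x\in X}F(x)^2.
\]
We will often use that $\sum_{x\in X}|F(x)|\le\mu(X)$.

\subsection{Basic tools}

The next definition lists three situations in which the potential can be lowered cheaply.

\begin{definition}
Given a decomposition on $Z$, a flat $Y\subseteq Z$ is \emph{settled} if at least one of the
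following holds.
\begin{enumerate}
\item[(S1)] $Y$ is disjoint from some $H_t$.
\item[(S2)] $\nrm FY\le\nrm FZ-1/4$.
\item[(S3)] There is a subspace $U\subseteq\vec Y$ for which $s=\nrm{P_UF}Y$ satisfies
$s\ge3/4$ and $\mu(Y)\le A^{2000s}|U|$.
\end{enumerate}
\end{definition}

\begin{lemma}[Main Lemma for decompositions]\label{lem:round}
There is an absolute constant $C_2$ with the following property. For every decomposition on
$Z$ with $\Phi\le20A$ and $F\not\equiv0$, there is a \pdt{} on $Z$ with at most $A^{C_2}$
leaves, all of them settled.
\end{lemma}

We prove this in Section~\ref{sec:round}, after three auxiliary lemmas. The first uses hashing
to separate the cosets of a subspace.

\begin{lemma}\label{lem:hash}
Let $Y\subseteq Z$ be a flat, $U\subseteq\vec Y$ a subspace and $r\ge1$ an integer. There is a
\pdt{} on $Y$ of depth at most $r$ in which every leaf $Y'$ is a union of cosets of $U$, one of
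which, $V$, satisfies $\mu(Y'\setminus V)\le2^{-r/2}\mu(Y)$.
\end{lemma}

\begin{proof}
Query $r$ independent uniformly random forms from $U^\perp$. Two distinct cosets of $U$ reach
the same leaf with probability $2^{-r}$. So we can fix the forms in such a way that the sum of
$\mu(V')\mu(V'')$, over ordered pairs of distinct cosets in the same leaf, is at most
$2^{-r}\mu(Y)^2$. Let $V$ be the coset with the largest $\mu(V)$ in a leaf $Y'$. That leaf
contributes
\[
\sum_{V'\subseteq Y'}\mu(V')\big(\mu(Y')-\mu(V')\big)
\ge\mu(Y')\,\mu(Y'\setminus V)\ge\mu(Y'\setminus V)^2
\]
to the sum, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:progress}
If $Y$ is settled, then for some $\Delta\ge1$ there is a \pdt{} on $Y$ with at most
$A^{5000\Delta}$ leaves, each of which has a decomposition of potential at most $\Phi-\Delta$.
\end{lemma}

\begin{proof}
Under (S1) or (S2), restrict the decomposition to $Y$ and take $\Delta=1$.

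Under (S3), let $\Delta=\max\{1,s\}$ and apply Lemma~\ref{lem:hash} with
$r=2\lceil3+2000s\log A\rceil\le5000\Delta\log A$. Each leaf $Y'$ contains a coset $V$ of $U$
with $\mu(Y'\setminus V)\le|U|/8$. Let $c$ be an integer nearest to $\E_VF$. Since
$|\E_VF|\le s$, we have $|c|\le s+1/2$.

On $Y'$ we have $P_UF=\sum_{V'}(\E_{V'}F)\ind{V'}$, where $V'$ runs over the cosets of $U$ in
$Y'$. Each indicator has norm $1$, so
\[
\nrm{P_UF-c\ind V}{Y'}\le\frac12+\sum_{V'\ne V}|\E_{V'}F|
\le\frac12+\frac{\mu(Y'\setminus V)}{|U|}\le\frac58.
\]
Together with $\nrm{F-P_UF}Y=\nrm FY-s$, this gives
$\nrm{F-c\ind V}{Y'}\le\nrm FZ-s+5/8$. Replace $F$ by $F-c\ind V$, and add $|c|$ signed copies
of $\ind V$ to the sum. The potential falls by at least $20(s-5/8)-(s+1/2)=19s-13$. This is at
least $\Delta$, because $s\ge3/4$.
\end{proof}

For $T\subseteq[L]$, the \emph{cell} $Q_T$ is the set of $x\in Z$ that lie in $H_t$ exactly
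when $t\in T$. The cells partition $Z$, and $F-f$ is constant on each of them. The third lemma
concentrates $\mu$ on one cell. It adapts the isolation argument of \cite{MVV87}.

\begin{lemma}\label{lem:isolate}
Suppose that $F\not\equiv0$ and $0<\delta<1$. There are $T\subseteq[L]$ and affine functions
$\ell_1,\dots,\ell_q$ on $Z$, where $q\le4L^2\lceil L+\log(1/\delta)\rceil$ and each $\ell_i$
vanishes on some $H_t$, such that their common zero set $Z'$ satisfies
\[
\mu(Z'\setminus Q_T)<\delta\,\mu(Z').
\]
In particular, $Z'$ is a flat on which $F$ is not identically zero.
\end{lemma}

\begin{proof}
If $L=0$, take $Z'=Z$. Otherwise let $R=2\lceil L+\log(1/\delta)\rceil$. Choose
$r_1,\dots,r_L\in[2L]$ independently and uniformly, and put
\[
\phi(T)=\log\mu(Q_T)-R\sum_{t\notin T}r_t,\qquad\text{where }\log0=-\infty.
\]
Call $t$ \emph{ambiguous} if $\max_{T\ni t}\phi(T)$ and $\max_{T\not\ni t}\phi(T)$ are finite
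and differ by less than $R/2$. When the other $r_{t'}$ are fixed, the difference moves in
steps of $R$ as $r_t$ varies, so at most one value of $r_t$ makes $t$ ambiguous. By the union
bound, we can fix $r_1,\dots,r_L$ so that no index is ambiguous.

Let $T$ maximize $\phi$; note that $\phi(T)$ is finite. For $T'\ne T$, considering an index in
the symmetric difference of $T$ and $T'$ shows that $\phi(T')\le\phi(T)-R/2$.

Now for each $t$ choose $Rr_t$ independent uniformly random affine functions vanishing on
$H_t$, and let $Z'$ be the common zero set of all the chosen functions. A point of $Q_{T'}$ lies
in $Z'$ with probability $\prod_{t\notin T'}2^{-Rr_t}$. Hence
$\E\,\mu(Z'\cap Q_{T'})=2^{\phi(T')}$ for every $T'$, and
\[
\E\,\mu(Z'\setminus Q_T)<2^{L-R/2}\,2^{\phi(T)}\le\delta\,\E\,\mu(Z').
\]
Some outcome satisfies the required inequality. It uses at most $2L^2R$ functions.
\end{proof}

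\subsection{Proof of Lemma~\ref{lem:round}}\label{sec:round}

With $C_1$ from Theorem~\ref{thm:pfr}, set
\begin{gather*}
K=A^{3C_1},\qquad\alpha_0=\frac1{100A^2K},\qquad\tau=\frac{\alpha_0}{200A},\\
J=\lceil4A\ln(1/\alpha_0)\rceil,\qquad D=\lceil100A^2\rceil,\qquad
\delta=\frac{\tau\,2^{-J-D}}{2K}.
\end{gather*}
The quantities $K$, $1/\alpha_0$, $1/\tau$, $J$ and $\log(1/\delta)$ are all $A^{O(1)}$. We
construct the tree in five steps.

\paragraph{Step 1: concentrating on one cell.}
Apply Lemma~\ref{lem:isolate}. Query $\ell_1,\dots,\ell_q$ in order, and stop at the first
nonzero answer. This creates at most $q=A^{O(1)}$ leaves, each settled by (S1), and one further
node $Z'$. Put $Q=Q_T\cap Z'$ and $B=Z'\setminus Q$, so that $\mu(B)<\delta\mu(Z')$. There is
an integer $c$ such that $F=f+c$ on $Q$.

\paragraph{Step 2: the case $c\notin\{0,-1\}$.}
Here $F$ has constant sign on $Q$, and $|F|\ge1$ there. Let
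$W=Z'\cap\bigcap_{t\in T}H_t$, which is a flat containing $Q$.

Suppose first that $|Q|\ge0.9|W|$. We have $\mu(Z')\le2\mu(Q)\le2A^2|W|$, and therefore
\[
|\E_WF|\ge0.9-\mu(B)/|W|\ge0.9-2\delta A^2\ge3/4.
\]
Taking $U=\vec W$, we get $\nrm{P_UF}{Z'}\ge|\E_WF|\ge3/4$. So $Z'$ is settled by (S3).

Suppose next that $|Q|<0.9|W|$. The flats $H_t$ with $t\notin T$ cover $W\setminus Q$, so one of
them satisfies $|H_t\cap W|>|W|/(10L)$. Thus $H_t\cap W$ is cut out of $W$ by at most
$\log(10L)$ affine functions on $Z$ that vanish on $H_t$. Query these in order, stopping at the
first nonzero answer. A nonzero answer gives a leaf settled by (S1). The remaining leaf $Z''$
is disjoint from $Q$ and has $|Z''|\ge|Z'|/(10L)$. Hence
\[
\E_{Z''}F^2\le10L\delta\,\E_{Z'}F^2\le\tfrac12\E_{Z'}F^2,
\]
and $Z''$ is settled by (S2), by Corollary~\ref{cor:fold}. This proves the lemma when
$c\notin\{0,-1\}$.

\paragraph{Step 3: concentrating on one coset.}
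From now on $c\in\{0,-1\}$. Conditions (S2) and (S3) are unchanged when $F$ is replaced by
$-F$, so we may assume that $F$ takes values in $\B$ on $Q$. Let $S=\{x\in Q:F(x)=1\}$. Then
$F=\ind S+F\ind B$ on $Z'$, and $0<\mu(Z')\le2|S|$.

Put $\sigma=|S|/|Z'|$. Taking Fourier transforms on $Z'$ and applying H\"older's inequality
twice, we get
\[
\sigma=\sum_\gamma\hat F(\gamma)\widehat{\ind S}(\gamma)
\le\Big(\sum_\gamma|\hat F(\gamma)|\Big)^{1/2}
\Big(\sum_\gamma\hat F(\gamma)^2\Big)^{1/4}
\Big(\sum_\gamma\widehat{\ind S}(\gamma)^4\Big)^{1/4}.
\]
The first two sums on the right are at most $A$ and $2\sigma$. So the number of solutions of
$x_1+x_2=x_3+x_4$ in $S$, which is $|Z'|^3\sum_\gamma\widehat{\ind S}(\gamma)^4$, is at least
$|S|^3/(2A^2)\ge|S|^3/A^3$. Theorem~\ref{thm:pfr}, applied inside $Z'$, gives a flat
$V_*\subseteq Z'$ with $|V_*|\le|S|\le K|S\cap V_*|$. Let $U=\vec V_*$. Then
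\begin{equation}\label{eq:mass}
\mu(Z')\le2K|U|,\qquad\mu(B)\le2^{-J-D}\tau|U|,\qquad v:=\E_{V_*}F^2\ge1/K.
\end{equation}

Let $h=F|_{V_*}$ and $\Xi=\{\xi:|\hat h(\xi)|\ge v/(2A)\}$. Then $|\Xi|\le2A^2/v\le2A^2K$. The
coefficients outside $\Xi$ contribute at most $v/2$ to $\sum_\xi\hat h(\xi)^2=v$, and
$\max|\hat h|\le v$ by Lemma~\ref{lem:facts}. It follows that
$\sum_{\xi\in\Xi}|\hat h(\xi)|\ge1/2$. Let $\Gamma$ be the set of forms on $\vec Z'$ whose
restriction to $U$ lies in $\Xi$. By \eqref{eq:fibre},
\begin{equation}\label{eq:Gamma}
\sum_{\gamma\in\Gamma}|\hat F(\gamma)|\ge1/2,\qquad\text{and}\qquad
|\Gamma|=|\Xi|\,|Z'|/|U|.
\end{equation}

Apply Lemma~\ref{lem:hash} to $Z'$ and $U$ with $r=2\lceil\log(2K/\tau)\rceil$. This creates at
most $2^r=A^{O(1)}$ nodes $Y$. Each contains a coset $V$ of $U$ with
$\mu(Y\setminus V)\le\tau|U|$.

Suppose that $\mu(Y)\le3\alpha_0|U|$. By Cauchy--Schwarz and Parseval,
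\[
\sum_{\gamma\in\Gamma}|\widehat{F\ind Y}(\gamma)|
\le\sqrt{|\Gamma|\,\mu(Y)/|Z'|}\le\sqrt{2A^2K\cdot3\alpha_0}<1/4.
\]
Since $U\subseteq\vec Y$, the complement of $\Gamma$ is a union of cosets of $\vec Y^\perp$. By
\eqref{eq:fibre} and \eqref{eq:Gamma},
\[
\sum_{\gamma\notin\Gamma}|\widehat{F\ind Y}(\gamma)|
\le\sum_{\gamma\notin\Gamma}|\hat F(\gamma)|\le\nrm F{Z'}-1/2.
\]
Adding the two estimates shows that $Y$ is settled by (S2).

At each of the other nodes we have
$|S\cap V|\ge\mu(Y)-\mu(Y\setminus V)-\mu(B)\ge\alpha_0|V|$. We continue from each such node
separately.

\paragraph{Step 4: increasing the density.}
We maintain flats $V\subseteq Y$, where $Y$ is the current node, such that after $j$ iterations
\begin{equation}\label{eq:inv}
|V|=2^{-j}|U|,\qquad\mu(Y\setminus V)\le\tau|V|,\qquad
\alpha:=\frac{|S\cap V|}{|V|}\ge\alpha_0\Big(1+\frac1{2A}\Big)^j.
\end{equation}
This holds for $j=0$. We stop as soon as $\alpha>1/10$. Since $\alpha_0(1+1/(2A))^J\ge1$, we
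always have $j\le J$. So \eqref{eq:mass} gives, throughout,
\begin{equation}\label{eq:bad}
\mu(B)\le2^{-D}\tau|V|.
\end{equation}

Suppose that $\alpha\le1/10$. Let $\theta$ be the largest absolute value of a Fourier
coefficient of $\ind S-\alpha$, viewed as a function on $V$. By Plancherel's identity,
\[
A\theta\ge\E_V[F(\ind S-\alpha)]=\alpha(1-\E_VF)\ge\alpha(1-\alpha-\tau)\ge\alpha/2.
\]
Thus $\theta\ge\alpha/(2A)\ge100\tau$. The corresponding character splits $V$ into halves $V^+$
and $V^-$, on which $S$ has density $\alpha+\theta$ and $\alpha-\theta$ respectively.

Take an affine function on $Y$ that is $0$ on $V^+$ and $1$ on $V^-$, and add to it a uniformly
random affine function vanishing on $V$. The result $\ell$ is zero at each point of
$Y\setminus V$ with probability $1/2$. Write $Y^+$ and $Y^-$ for the flats $\{\ell=0\}$ and
$\{\ell=1\}$, and fix $\ell$ so that $\mu(Y^+\setminus V^+)\le\mu(Y\setminus V)/2$. Query
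$\ell$. The pair $V^+\subseteq Y^+$ satisfies \eqref{eq:inv} with $j+1$ in place of $j$, and we
continue with it.

We now show that $Y^-$ is settled. Let $\rho=|V|/|Y|=|V^-|/|Y^-|$ and
$X=(Y\setminus V)\cup(V\cap B)$. By \eqref{eq:inv} and \eqref{eq:bad}, $\mu(X)\le2\tau|V|$.
Consider the function on $Y$ given by
\[
g=F-\alpha\ind V=(\ind S-\alpha)\ind V+F\ind X.
\]
Its Fourier coefficients are at most $\rho\theta+2\rho\tau\le1.02\rho\theta$ in absolute value.
Moreover,
\[
g^2=\big((1-2\alpha)\ind S+\alpha^2\big)\ind V+\psi,
\]
where $\psi=F^2$ on $Y\setminus V$, $\psi=F^2-2\alpha F$ on $V\cap B$, and $\psi=0$ elsewhere.
Since $F$ is integer-valued, $0\le\psi\le2F^2\ind X$. Hence
$\E_{Y^-}\psi-\E_Y\psi\le\E_Y\psi\le4\rho\tau$, and
\[
\E_Yg^2-\E_{Y^-}g^2\ge\rho(1-2\alpha)\theta-4\rho\tau\ge0.76\rho\theta.
\]
Lemma~\ref{lem:fold} gives $\nrm g{Y^-}\le\nrm gY-0.7$. On each of $Y$ and $Y^-$, the norms of
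$F$ and $g$ differ by at most $\alpha\le1/10$. So $\nrm F{Y^-}\le\nrm FY-1/2$, and $Y^-$ is
settled by (S2).

\paragraph{Step 5: the dense case.}
It remains to treat the final pair $V\subseteq Y$, for which $\alpha>1/10$. We show that $Y$ is
settled by (S3). Now let $h=F|_V$ and $v=\E_Vh^2>1/10$. The function $h$ need not be bounded by
$2$, so we average it before applying Lemma~\ref{lem:heavy}.

At most $D$ forms $\xi$ satisfy $|\hat h(\xi)|\ge1/(100A)$. Let $U_1\subseteq\vec V$ be their
common kernel, so that $|U_1|\ge2^{-D}|V|$, and put $\bar h=P_{U_1}h$. By \eqref{eq:bad},
\[
|\bar h|\le1+\mu(B)/|U_1|\le2.
\]
The coefficients of $\bar h$ are either coefficients of $h$ or zero, so they are at most $v$ in
absolute value. Only coefficients smaller than $1/(100A)$ were discarded, so
\[
\E_V\bar h^2\ge v-\frac1{100}>\frac34v+\frac1{100}.
\]
Apply Lemma~\ref{lem:heavy} to $\bar h$ with $a=3/4$ and $\lambda=1/(1000\log A)$. We obtain a
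subspace $\Lambda$ with $\sum_{\xi\in\Lambda}|\hat h(\xi)|>3/4+\lambda\dim\Lambda$. Let
$U_2=\Lambda^\perp\subseteq\vec V$. Then
\[
s:=\nrm{P_{U_2}F}Y\ge\nrm{P_{U_2}F}V=\sum_{\xi\in\Lambda}|\hat h(\xi)|
>\frac34+\lambda\dim\Lambda.
\]
In particular $s\ge3/4$ and $2^{\dim\Lambda}\le A^{1000s}$. By \eqref{eq:inv} and
\eqref{eq:bad},
\[
\mu(Y)\le(1+2\tau)|V|\le2\cdot2^{\dim\Lambda}|U_2|\le A^{2000s}|U_2|.
\]
So (S3) holds with the subspace $U_2$.

All leaves are now settled. There are at most $q+2^r(J+1)=A^{O(1)}$ of them, which completes
the proof of Lemma~\ref{lem:round}. \qed

\subsection{Proofs of Theorem~\ref{thm:structure} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $C=C_2+5000$. We show by induction on $\lfloor\Phi\rfloor$ that if $Z$ has a decomposition
of potential $\Phi\le20A$, then there is a \pdt{} on $Z$ with at most $A^{C\Phi}$ leaves, on each
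of which $f$ is a signed sum of at most $\Phi$ indicators of flats.

If $F\equiv0$, a single leaf suffices. This covers the base case, because a nonzero
integer-valued function has norm at least $1$. Otherwise take the tree of
Lemma~\ref{lem:round}. Extend each of its leaves first by Lemma~\ref{lem:progress} and then by
the induction hypothesis. For some $\Delta\ge1$, the resulting subtree has at most
\[
A^{5000\Delta}A^{C(\Phi-\Delta)}=A^{C\Phi-C_2\Delta}\le A^{C\Phi-C_2}
\]
leaves. There are at most $A^{C_2}$ such subtrees, which completes the induction. The theorem
is the case $Z=\Z_2^n$, $F=f$, $L=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For item 1, add up the representations of $f$ on the leaves of the tree of
Theorem~\ref{thm:structure}. This writes $f$ as a signed sum of $A^{O(A)}$ indicators of flats.
A flat $H$ that does not contain $0$ satisfies $\ind H=\ind{\mathrm{span}(H)}-\ind{\vec H}$.

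For item 2, we use the standard balancing argument. A binary tree with $k\ge2$ leaves has a
node with between $k/3$ and $2k/3$ leaves below it. Ask whether the input lies in the flat of
this node. If it does, continue in its subtree. If not, delete that subtree and contract its
parent. After $O(A\log A)$ queries we know which leaf of the tree of
Theorem~\ref{thm:structure} contains the input. At most $20A$ further queries determine $f$.

For item 3, we simulate the tree of item 2, of depth $d$, by the backtracking method of Feige,
Raghavan, Peleg and Upfal \cite{FRPU94}. To test whether $x\in H$, evaluate four random affine
functions vanishing on $H$, and accept if all are zero. The test always accepts when $x\in H$,
and accepts with probability $1/16$ otherwise. (A test for the empty set always rejects.)

Start at the root. In each round, test the intersection of the flats that were answered
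``yes'' on the path to the current node. If this test rejects, move to the parent. If it
accepts and the node is not a leaf, test the flat of the node and move to the corresponding
child.

A ``no'' answer is never wrong. So once the correct leaf is reached, it is never left. At any
other node, the distance to the correct leaf decreases by $1$ with probability at least
$15/16$, and otherwise increases by at most $1$. The expected number of rounds needed to reach
that leaf is therefore at most $8d/7$. By Markov's inequality, after $4d$ rounds we are there
with probability at least $2/3$. Each round makes at most eight parity queries.
\end{proof}

\section{Functions over $\Z_p^n$}\label{sec:p}

Let $p$ be an odd prime. The characters are now $\chi_\gamma=e^{2\pi i\gamma/p}$, and
$\hat f(\gamma)=\E[f\overline{\chi_\gamma}]$. A $\oplus_p$-DT is a $p$-ary tree that queries
linear forms over $\Z_p$. The size bound of \cite{STV17} in this setting is
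$p^{O_p(A^2)}n^{O_p(A)}$.

\begin{theorem}\label{thm:p}
Let $n\ge2$. Every $f:\Z_p^n\to\B$ with $\|\hat f\|_1\le A$ has a $\oplus_p$-DT of size
$n^{O_p(A)}$. If $A\ge6$ and $n\ge A^4$, then some such $f$ needs size at least
$(n/A^4)^{(A-2)/4}$.
\end{theorem}

For the biased case we use the following result.

\begin{lemma}[{\cite[Lemma 4.1, item 3]{STV17}}]\label{lem:stv}
There is a constant $0<c\le1$, depending only on $p$, such that every non-constant
$g:\Z_p^n\to\{\pm1\}$ admits a nonzero linear form with the following property. On at least
$p-1$ of its level sets $Y$, we have $\nrm gY\le\|\hat g\|_1-c\max|\hat g|$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
The proof of Theorem~\ref{thm:lower} applies with $\Z_p$ in place of $\Z_2$, since $Y_0$ and
$Y_1$ still go to different children.

For the upper bound, we first check Lemma~\ref{lem:riesz}. Choose complex numbers $\sigma_i$ of
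modulus $1$ with $\hat h(\gamma_i)=\sigma_i|\hat h(\gamma_i)|$, and use the product
$\prod_i(1+\rho\operatorname{Re}(\sigma_i\chi_{\gamma_i}))$. For $|\rho|\le1$ it is nonnegative
and has mean $1$. The combinations of the $\gamma_i$ with coefficients in $\{0,\pm1\}$ are
distinct, so again $\sum_j|a_j|\le A$ and $a_1=\sum_i|\hat h(\gamma_i)|$. The rest of that proof,
and the proof of Lemma~\ref{lem:heavy}, are unchanged.

Now follow the proof of Theorem~\ref{thm:upper} with $\eta=c/(8p)$ and
$\lambda=\eta/(20\log A)$. The balanced case is the same. In the biased case, assume that
$\alpha\le\eta$ and query the form that Lemma~\ref{lem:stv} gives for $g=1-2f$ on $Z$. We have
$3/4\le\E_Zg\le1$, and every child $Y$ has $\E_Yg\ge1-2p\eta=1-c/4$. So $p-1$ of the children,
which we call good, satisfy
\[
2N(Y)=\nrm gY-\E_Yg\le\nrm gZ-\frac{3c}4-\Big(1-\frac c4\Big)\le2N(Z)-\frac c2.
\]
A path thus has at most $4A/c$ good answers. A leaf is determined by the positions and values
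of these, together with the at most $A/\lambda$ answers given in the balanced case. The size is
at most $p^{A/\lambda}(pn+1)^{4A/c}$, which is $n^{O_p(A)}$ when $A\le n$. When $A>n$, the
trivial bound $p^n$ suffices.
\end{proof}

\section{Conclusions and open problems}\label{sec:open}

We have determined, up to the constant in the exponent, how large a parity decision tree must
be for a function of spectral norm $A$ on $n\ge A^5$ variables. For fixed $A\ge6$ and growing
$n$, the best exponent of $n$ lies between $(A-2)/4$ and $A$. It would be interesting to find
its exact value, and to settle the range in which $n$ is a small power of $A$.

We do not know whether the factor $\log A$ in Corollary~\ref{cor:main} is needed. For item 1 the
gap is much wider. The best lower bound we know of on the length of \eqref{eq:GS} is
$\Omega(A^2)$ (see \cite{San19}), and the question from \cite{STV17} of whether a polynomial
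length always suffices is not resolved here.

Finally, our proof of Theorem~\ref{thm:structure} uses that $f$ is Boolean and that the group
is $\Z_2^n$. Does the bound $2^{O(A\log A)}$ hold for all integer-valued functions, or over
other abelian groups?

\end{document}
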